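\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Isoc}{\mathrm{Isoc}_G}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bB}{\mathbb B}
\newcommand{\bL}{\mathbb L}
\newcommand{\bZ}{\mathbb Z}
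\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Lie}{\operatorname{Lie}}

\title{On the Langlands duals of $p$-adic Deligne--Lusztig spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the depth zero Borel--Moore homology of the $p$-adic Deligne--Lusztig spaces $\dot X_{\dot w}(b)$ of an unramified reductive group in terms of the dual group. The element $w$ is any elliptic element of minimal length, $b$ is arbitrary, and the character of the torus may be singular. As $b$ varies, the homology forms a sheaf on the stack of isocrystals. We prove that Zhu's tame categorical local Langlands correspondence sends this sheaf to the direct image of a line bundle on a Deligne--Lusztig space of Langlands parameters. The latter is a derived thickening of Steinberg cross sections in the dual group. In particular, the Whittaker vectors in the homology are differential forms on these cross sections.
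\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $k$ and an unramified reductive $k$-group $G$. Lusztig \cite{Lus79} proposed to construct representations of $G(k)$ in the homology of infinite-dimensional analogues of the varieties of \cite{DL76}. Ivanov \cite{Iva23a} defined these analogues in general. They are the $p$-adic Deligne--Lusztig spaces $X_w(b)$ and their covers $\dot X_{\dot w}(b)$. A main reason to study them is the hope that their homology is governed by the local Langlands correspondence. Chan and Ivanov \cite{CI23} confirmed this for inner forms of $\mathrm{GL}_n$ and sufficiently generic characters of the Coxeter torus.

The computations in the literature pass through a parahoric subgroup. For $w$ Coxeter and $b$ basic, $\dot X_{\dot w}(b)$ splits into translates of one integral piece. This is due to Ivanov \cite{Iva23b} for classical groups and to Nie \cite{Nie23} in general. Much is now known about the cohomology of the integral piece, for all elliptic tori \cite{Cha24,Nie24,IN25,LNY26}. The Langlands parameters of some of the resulting supercuspidal representations have been computed \cite{Fen24,IN25}, and they factor through the $L$-group of the torus. These methods do not describe the whole space when $w$ is not Coxeter or $b$ is not basic. Nor do they say what the homology means on the Galois side when the character of the torus is singular.

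We treat all these cases together, in depth zero. Our main result, Theorem~\ref{thm:main}, is that \emph{the Langlands dual of a $p$-adic Deligne--Lusztig space is again a Deligne--Lusztig space}. On one side, the Frobenius of an isocrystal moves a Borel subgroup of $G$ into relative position $w$. On the other, the Frobenius of a Langlands parameter does the same to a Borel subgroup of the dual group. For non-singular characters the second space consists of parameters of the torus. For singular characters it is larger, and it is described by Steinberg's cross section.

\subsection{Setup}\label{sec:setup}
We write $\mathbb F_q$ for the residue field of $k$, $p$ for its characteristic, $\varpi$ for a uniformizer, and $\sigma$ for the Frobenius of the completed maximal unramified extension $\breve k$. Coefficients are in $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. Choose a $k$-rational pinning of $G$, with torus $T$ and opposite Borel subgroups $B=TU$ and $TU^-$. Let $N$ be the normalizer of $T$, $W$ the Weyl group and $\widetilde W=X_*(T)\rtimes W$ the extended affine Weyl group.

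Throughout, $w\in W$ is \emph{elliptic} ($w\sigma$ fixes no non-zero vector in the span of the coroots) and of \emph{minimal length} in its $\sigma$-conjugacy class. Every elliptic unramified maximal torus of $G$ is the twist $T_w$ of $T$ by such an element. Let $\dot w\in N(\breve k)$ be any lift of $w$, and write its image in $\widetilde W$ as $\tilde w=\varpi^\nu w$. For $b\in G(\breve k)$ put
\[
\dot X_{\dot w}(b)=\{gU\in L(G/U): g^{-1}b\sigma(g)\in L(U\dot wU)\},
\]
where $L$ is the perfect loop functor. It carries commuting actions of $T_w(k)$ and of the $\sigma$-centralizer $G_b(k)$ of $b$. Let $\bar X(b)$ be its quotient by the pro-$p$ group $T_w(k)_{0+}$.

In Section~\ref{sec:tower} we show that $\bar X(b)$ is an increasing union of towers of affine line bundles over finite-dimensional spaces. This allows us to define its renormalized Borel--Moore homology groups $H_j(b)$, which are smooth representations of $G_b(k)$. They are the stalks of one sheaf $\cR_{\dot w}$ on the stack of isocrystals $\Isoc=LG/\Ad_\sigma LG$:
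\[
H_j(b)=H^{-j}(i_b^!\cR_{\dot w}),
\]
where $i_b$ is the inclusion of the Newton stratum of $b$. We have $\cR_{\dot w}=\bigoplus_\theta\cR_{\dot w,\theta}$, with $\theta$ running through the characters of the finite group $T_w(k)_0/T_w(k)_{0+}$.

Let $\hat T\subseteq\hat B=\hat T\hat U\subseteq\hat G$ be the dual groups over $\Lambda$. Fix a square root of $q$ and a generator of tame inertia. The characters $\theta$ are then identified with the elements $\theta\in\hat T$ such that $w\sigma(\theta)=\theta^q$. The stack of tame Langlands parameters is
\[
\Loc=\{(\tau,\varphi)\in\hat G\times\hat G\sigma:\varphi\tau\varphi^{-1}=\tau^q\}/\hat G .
\]
Zhu \cite{Zhu25} constructed an equivalence $\bL\colon\Shv^{\rm tame}(\Isoc)\to\IndCoh(\Loc)$. Its source consists of the sheaves whose stalks have depth zero.

\subsection{Main result}
Let $\cY_w$ classify a parameter $(\tau,\varphi)$ together with a Borel subgroup $B'\subseteq\hat G$ such that
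\[
\tau\in B'\qquad\text{and}\qquad (B',{}^\varphi B')\text{ has relative position }w .
\]
It has a natural derived structure (Section~\ref{sec:spectral}), a forgetful map $\pi\colon\cY_w\to\Loc$, and a line bundle $\cO(\mu)$ for each $\mu\in X_*(T)=X^*(\hat T)$. Let $\cY_{w,\theta}$ be the part where $\tau$ maps to $\theta$ in the torus quotient of $B'$. Let $\hat N_w\subseteq \hat G\sigma$ be the $\hat T$-torsor of lifts of $w\sigma$. Put $\hat S={}^w\hat U\cap\hat U^-$, and let $\hat S_\theta$ be the centralizer of $\theta$ in $\hat S$.

\begin{thm}\label{thm:main}
Let $G$ be any unramified group, and let $w$, $\dot w$, $\theta$ be as above.
\begin{enumerate}
\item There is an isomorphism
\[
\bL(\cR_{\dot w,\theta})\cong\pi_*\cO_{\cY_{w,\theta}}(\nu).
\]
\item The map $\pi$ is affine, the classical stack underlying $\cY_{w,\theta}$ is $Y_\theta=(\hat S_\theta\times\hat N_w)/\hat T$, and $\pi(s,n)=(\theta,sn)$. The cohomology sheaf of $\bL(\cR_{\dot w,\theta})$ in degree $-j$ is $\pi_*\Omega^j(\nu)$, where $\Omega^j$ is the bundle on $Y_\theta$ of $j$-forms along $\hat S_\theta$.
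\end{enumerate}
\end{thm}

There is no condition on $p$, $q$ or $\theta$. The theorem expresses each homology group, for each $b$, through coherent sheaves. Namely, if $K\subseteq G_b(k)$ is the pro-$p$ radical of a parahoric subgroup, adjunction gives
\[
H_j(b)_\theta^K\cong\Ext^{-j}_{\Loc}\bigl(\bL(i_{b!}\cind_K^{G_b(k)}\Lambda),\ \pi_*\cO_{\cY_{w,\theta}}(\nu)\bigr).
\]

The proof runs as follows. A discrete form of Rolle's theorem attaches to $w$ a ray in the apartment of $T$. The alcoves along this ray give a sequence of affine Deligne--Lusztig varieties that approximates $\bar X(b)$. We lift the maps between their homologies to the affine Hecke category, where they form a sequence converging to the standard intertwining operator of $w$. A computation in rank one then identifies this operator with the Bruhat stratum of $w$ in the Steinberg stack of $\hat G$. The Frobenius fixed points of that stratum form $\cY_w$.

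We use Zhu's equivalences without proof, and Theorem~\ref{thm:zhu} lists the properties we need. Spectral Deligne--Lusztig stacks were introduced in \cite{Zhu25}, where affine Deligne--Lusztig induction is matched with its spectral counterpart. What we add is that the $p$-adic spaces correspond to single Bruhat strata. We do not treat characters of positive depth. We also make no claim about the homology functor $f_\natural$ used in \cite{IN24}, which for singular spaces need not be determined by Borel--Moore homology.

Call $\theta$ \emph{non-singular} if no root of $\hat G$ takes the value $1$ on it. The first part of the next corollary is the expected functoriality from the torus. The second is an eigensheaf property, which survives for singular $\theta$.

\begin{cor}\label{cor:functorial}\leavevmode
\begin{enumerate}
\item The complex $\bL(\cR_{\dot w,\theta})$ lies in a single degree if and only if $\theta$ is non-singular. It is then the direct image of a line bundle on a component of the stack of parameters of $T_w$, under an unramified $L$-embedding ${}^LT_w\to{}^LG$.
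\item Let $V$ be a representation of $\hat G$ with weights $\mu_1,\dots,\mu_r$, regarded as a vector bundle on $\Loc$. Then $V\otimes\bL(\cR_{\dot w,\theta})\cong\bigoplus_i\bL(\cR_{\varpi^{\mu_i}\dot w,\theta})$ for all $\theta$.
\end{enumerate}
\end{cor}

\subsection{Quasi-split case}\label{sec:qs}
For $b=1$ we obtain statements that involve no categories. Let $I^+(k)\subseteq G(k)$ be the standard pro-$p$ Iwahori subgroup. Let $\psi$ be the inflation to $I^+(k)$ of the generic character of $U(\mathbb F_q)$ that normalizes $\bL$. For a representation $H$, let $H^\psi$ be the $\psi$-eigenspace.

\begin{cor}\label{cor:whittaker}\leavevmode
\begin{enumerate}
\item We have $H_j(1)_\theta^\psi\cong\Gamma(Y_\theta,\Omega^j(\nu))$. If $G$ is semisimple and $\nu=0$, this reads
\[
H_j(1)_\theta^\psi\cong\Gamma(\hat S_\theta,\Omega^j)^{\hat T^{w\sigma}}.
\]
\item If $\nu=0$, then $H_j(1)_\theta\neq0$ for every $j$ with $0\le j\le\dim\hat S_\theta$. In particular, the homology of a singular character is never concentrated in one degree.
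\item If $\nu=0$, $\theta=1$ and $w$ is not Coxeter, then none of the $G(k)$-representations $H_j(1)_\theta$ with $0\le j\le\ell(w)$ is finitely generated.
\end{enumerate}
\end{cor}

By (iii), the decomposition theorem of \cite{Iva23b,Nie23} has no analogue beyond the Coxeter case, even in homology. As an example of (i), let $G$ be split adjoint of rank $r$, $w$ Coxeter and $\theta=1$. Then $\hat T^{w}$ is central and $\hat S\cong\hat G/\!/\hat G$ by \cite{Ste65}. So $H_j(1)^\psi_\theta$ is the module of $j$-forms on $\hat G/\!/\hat G$, which is free of rank $\binom rj$. This agrees with the exterior powers of the reflection representation that Lusztig found in the cohomology of the classical Coxeter variety \cite{Lus76}.

\subsection{Two related results}
Two steps of the proof are of independent use. The first, Theorem~\ref{thm:tower}, approximates $\bar X(b)$ by affine Deligne--Lusztig varieties. A relation of this kind was found for $\mathrm{GL}_n$ in \cite{CI21} and was expected for other groups in \cite[Section~1.2]{Iva23b}. Its proof does not use \cite{Zhu25}.

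The second, Theorem~\ref{thm:intertwiner}, concerns an arbitrary element of $W$. In the affine Hecke algebra, the intertwining operator of a simple reflection has a denominator, which can be expanded in a geometric series. We categorify this expansion. On the dual side, summing the series amounts to allowing poles along the boundary of a Bruhat stratum.

\subsection*{Outline}
Section~\ref{sec:prelim} collects what we need from \cite{Zhu25}. Section~\ref{sec:cross} treats Steinberg's cross section for $LG$ and for $\hat G$, and determines $\cY_w$. Section~\ref{sec:tower} contains the approximation and the definition of $\cR_{\dot w}$. Intertwining operators are studied in Section~\ref{sec:intertwiners}. The results stated above are proved in Section~\ref{sec:proof}.

\section{Setup and preliminaries}\label{sec:prelim}

\subsection{More notation}
Schemes over $\overline{\mathbb F}_q$ are perfect, and Tate twists are omitted. We write $\omega$ for dualizing complexes. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the roots of $G$, and put $\Phi_u=\Phi^-\cap u\Phi^+$ for $u\in W$. Let $T_{0+}\subseteq T_0\subseteq LT$ be the group of positive loops and its pro-unipotent radical, and put $\mathbb T=T_0/T_{0+}$.

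Affine roots are regarded as functions on the reduced apartment of $T$ over $\breve k$, on which $\varpi^\mu$ acts as translation by $-\mu$. An affine root $a$ with gradient $\alpha$ gives a subgroup $U_a\subseteq LU_\alpha$, with $U_a/U_{a+1}\cong\Ga$. For an alcove $\fc$, the group $I^+_\fc$ generated by $T_{0+}$ and the $U_a$ with $a|_\fc>0$ is the pro-unipotent radical of an Iwahori subgroup. Let $\fa$ be the $\sigma$-stable base alcove and $I^+=I_\fa^+$. If $\fc,\fc'$ are adjacent alcoves, exactly one affine root is negative on $\fc$ and positive on $\fc'$. We call its gradient the \emph{root of the step} from $\fc$ to $\fc'$.

We write $F=\Ad(\dot w)\circ\sigma$. It acts on $LG$, on the apartment, and on roots and affine roots, with $(Fa)(x)=a(F^{-1}x)$. For fixed $b$ we put $\cL(g)=g^{-1}b\sigma(g)\dot w^{-1}$, so that $\cL(gh)=h^{-1}\cL(g)F(h)$.

\subsection{Review of the affine Hecke category}\label{sec:hecke}
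The facts recalled here are in \cite[Section~4]{Zhu25}. Let $\cH^+=\Shv(I^+\backslash LG/I^+)$, with the convolution $\star$ formed by $!$-pullback and $*$-pushforward. For $v\in N(\breve k)$ let $\nabla^+_v$ be the $*$-extension of $\omega[-\ell(v)]$ from the double coset $I^+vI^+$. The unit is $\nabla^+_1$. Pulling back to $LG/\Ad_\sigma I^+$ and pushing forward to $\Isoc$ gives a colimit preserving functor
\[
\Ch\colon\cH^+\longrightarrow\Shv(\Isoc).
\]

We describe stacks over $\Isoc$ by their fibres over a variable point $b$ of $LG$. For $x,x'\in LG/I^+$ write $x\xrightarrow{v}x'$ if $x^{-1}x'\subseteq I^+vI^+$, and put $x^\sharp=b\sigma(x)$. By base change, $i_b^!\Ch(\nabla_v^+)[\ell(v)]$ is the Borel--Moore chain complex of the affine Deligne--Lusztig variety $\{x:x\xrightarrow{v}x^\sharp\}$. Here the chain complex of an ind-scheme is the colimit of those of its closed subschemes of finite type. Similarly, $\Ch(P\star A)$ is a direct image from the stack of chains $(x_0,x_1,x_0^\sharp)$. The \emph{rotation} $(x_0,x_1,x_0^\sharp)\mapsto(x_1,x_0^\sharp,x_1^\sharp)$ induces an isomorphism
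\begin{equation}\label{eq:rotation}
\Ch(P\star A)\cong\Ch(A\star\sigma P),
\end{equation}
natural in $P$ and $A$.

Let $\cH\subseteq\cH^+$ be the subcategory of $\mathbb T$-monodromic sheaves. It is monoidal, with its own unit $\one$. The functor $A\mapsto A\star\one$ is monoidal and right adjoint to the inclusion, and $\Ch(A\star\one)\to\Ch(A)$ is an isomorphism. Put $\nabla_v=\nabla^+_v\star\one$. Up to isomorphism it depends only on the image of $v$ in $\widetilde W$. It is invertible, and its inverse is the $!$-extension attached to $v^{-1}$. We have $\nabla_u\star\nabla_v\cong\nabla_{uv}$ when the lengths add.

Let $\cH_1\subseteq\cH$ consist of the sheaves supported on $T_0I^+$. It is stable under conjugation by each $\nabla_v$. The monodromic sheaves that are $*$-extended from the Bruhat cell of $v$ are the $\nabla_v\star C$ with $C\in\cH_1$. The ring $E=\End(\one)$ is the product of the completed local rings of $\hat T$ at its points of finite order prime to $p$. It acts on all objects of $\cH$ through left convolution, and conjugation by $\nabla_v$ acts on $E$ through the finite part of $v$. The idempotents of $E$ cut $\Ch(\nabla_v)$ into its isotypic parts for the finite group $\mathbb T^{v\sigma}$. This normalizes our identification of characters with elements of $\hat T$.

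We call a morphism $f\colon A\to A'$ between invertible objects of $\cH$ a \emph{generator} if composition with $f$ is a bijection from $E=\End(A)$ onto $\Hom(A,A')$. Isomorphisms are generators, and convolution with an invertible object preserves generators. Two generators with the same source and target differ by a unit of $E$.

Let $\dot s$ lift a simple affine reflection $s$. Given $x_0$, the chains $x_0\xrightarrow{\dot s}x_1\xrightarrow{\dot s^{-1}}x_2$ with $x_2=x_0$ form a closed affine line. Its fundamental class gives a map $\eta_s^+\colon\nabla^+_1\to\nabla^+_{\dot s}\star\nabla^+_{\dot s^{-1}}$, and hence a map $\eta_s\colon\one\to\nabla_s\star\nabla_s$.

\begin{lm}\label{lm:eta}
The map $\eta_s$ is a generator. Its cone is $\nabla_s\star C$ for a non-zero $C\in\cH_1$.
\end{lm}

\begin{proof}
In a chain as above, either $x_2=x_0$, or the relative position of $(x_0,x_2)$ lies in the Bruhat cell of $s$. By base change, $\eta_s^+$ is an isomorphism after $!$-restriction to $T_0I^+$. So its cone is $*$-extended from the cell of $s$, and the cone of $\eta_s$ has the form $\nabla_s\star C$. Since $R\!\Hom(\one,\nabla_s\star C)=0$, the map $\eta_s$ is a generator. Finally $C\ne0$, because for unipotent monodromy the $!$- and $*$-extensions from the cell of $s$ differ.
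\end{proof}

\subsection{Review of the tame categorical correspondence}\label{sec:spectral}
For a subgroup $H\subseteq\hat G$ let $\cP_H$ be the formal completion of the adjoint quotient stack $H/H$ along the elements whose semisimple part has finite order prime to $p$. Fibre products on this side are derived. The Steinberg stack $\cZ=\cP_{\hat B}\times_{\cP_{\hat G}}\cP_{\hat B}$ classifies triples $(\tau,B_1,B_2)$ with $\tau$ in both Borel subgroups, and $\IndCoh(\cZ)$ is monoidal under convolution. We write $\cO(\mu)$ for the line bundle of $\mu\in X^*(\hat T)$ on the first factor.

The Bruhat stratum of $u\in W$ is $\iota_u\colon\cZ_u^\circ=\cP_{\hat B\cap{}^u\hat B}\to\cZ$. In particular, $\cZ^\circ_1$ is the diagonal. The stack $H/H$ is the derived loop stack of the classifying stack of $H$, and forming loop stacks commutes with fibre products. Hence $\cZ^\circ_u\times_{\cP_{\hat B}}\cZ^\circ_v=\cZ^\circ_{uv}$ if the lengths add, and in that case
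\begin{equation}\label{eq:strata}
\iota_{u*}\omega\star\iota_{v*}\omega\cong\iota_{uv*}\omega .
\end{equation}
For a simple reflection $s\in W$ let $\cZ_s$ be the closure of $\cZ_s^\circ$. The condition $B_1=B_2$ cuts out a Cartier divisor $D_s\subseteq\cZ_s$, whose complement is $\cZ_s^\circ$.

The stack $\widetilde\Loc=\Loc\times_{\cP_{\hat G}}\cP_{\hat B}$ is also the fibre product of $\cZ\to\cP_{\hat B}\times\cP_{\hat B}$ with the graph of Frobenius. The resulting map $\widetilde\Loc\to\cZ$ sends $(\tau,\varphi,B')$ to $(\tau,B',{}^\varphi B')$. Let $\widehat\Ch\colon\IndCoh(\cZ)\to\IndCoh(\Loc)$ be $!$-pullback to $\widetilde\Loc$ followed by pushforward. We define
\[
\cY_w=\widetilde\Loc\times_\cZ\cZ_w^\circ .
\]
Thus $\cY_w$ classifies $B'$ and $\varphi$ with $(B',{}^\varphi B')$ in position $w$, together with $\tau\in B'\cap{}^\varphi B'$, subject to the derived equation $\varphi\tau\varphi^{-1}=\tau^q$ in the group ${}^\varphi B'$. The formal completions can be ignored in this description, as the equation forces the condition on the semisimple part of $\tau$.

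\begin{thm}[Zhu {\cite[Section~5]{Zhu25}}]\label{thm:zhu}
There are a monoidal equivalence $\bB\colon\cH\to\IndCoh(\cZ)$ and an equivalence $\bL\colon\Shv^{\rm tame}(\Isoc)\to\IndCoh(\Loc)$ with the following properties.
\begin{enumerate}
\item Objects of $\bB(\cH_1)$ are supported on the diagonal. The ring $E$ acts by functions of the image of $\tau$ in the torus quotient of $B_1$.
\item For dominant $\mu$ we have $\bB(\nabla_{\varpi^\mu})\cong\iota_{1*}\omega\otimes\cO(\mu)$.
\item For a simple reflection $s\in W$, both $\bB(\nabla_s)$ and $\bB(\nabla_s^{-1})$ have the form $\omega_{\cZ_s}(mD_s)$ with $m\in\bZ$.
\item We have $\bL\circ\Ch\cong\widehat\Ch\circ\bB$.
\item We have $\bL(i_{1*}\cind_{I^+(k)}^{G(k)}\psi)\cong\cO_{\Loc}$.
\end{enumerate}
\end{thm}

For unipotent monodromy $\bB$ is Bezrukavnikov's equivalence \cite{Bez16}. A Betti version for arbitrary monodromy is proved in \cite{DT25}. The two objects in (iii) are the mutually inverse braid group kernels of \cite{BR12}, given by the dualizing sheaf and the structure sheaf of the component of $s$.

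\section{Steinberg's cross section on both sides}\label{sec:cross}

\subsection{A positivity property of minimal length elements}
Let $\lambda$ be a regular dominant vector in the real span of the coroots. As $w$ is elliptic, there is a unique vector $y$ with
\[
F^{-1}y-y=\lambda .
\]
We choose $\lambda$ outside countably many hyperplanes, so that $\gamma(y)\ne0$ for all non-zero $\gamma\in\bZ\Phi$. Note that
\begin{equation}\label{eq:increase}
(F\gamma)(y)=\gamma(y)+\gamma(\lambda).
\end{equation}
The next lemma resembles the affineness criterion \cite[9.7]{DL76}, with $q$ replaced by $1$. Studying lengths through the linear action of $w\sigma$ follows He and Nie \cite{HN12}.

\begin{lm}\label{lm:rolle}
We have $\alpha(y)>0$ for all $\alpha\in\Phi_w$.
\end{lm}

\begin{proof}
Regard each $F$-orbit in $\Phi$ as a cycle, and consider the function $f(\alpha)=\alpha(y)$ on it. By \eqref{eq:increase}, $f(F\alpha)>f(\alpha)$ if $\alpha$ is positive and $f(F\alpha)<f(\alpha)$ otherwise. So the local maxima of $f$ are exactly the $\ell(w)$ elements of $\Phi^-\cap F\Phi^+=\Phi_w$.

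By ellipticity the sum of $f$ over a cycle is zero, so $f$ takes both signs on it. Let $m$ be the total number of maximal arcs on which $f>0$. Then $m$ is the number of roots with $\alpha(y)<0<\alpha(Fy)$. If $u\in W$ makes $u^{-1}y$ dominant, this number is $\ell(u^{-1}w\sigma(u))$. Minimality gives $m\ge\ell(w)$. Each of the $m$ arcs contains a local maximum, so all local maxima lie on these arcs.
\end{proof}

\subsection{The cross section}
Put $S={}^wU\cap U^-$ and $A={}^wU\cap U$, so that ${}^wU=A\cdot S$ and the roots of $S$ are $\Phi_w$. Proposition~\ref{prop:cross} below is known; see \cite{Ste65,HL12}, \cite[Proposition~5.3]{Iva23b} and \cite{Mal21,NTY24}. We deduce it from an estimate that we will need again.

Let $R$ be a $\breve k$-algebra with an automorphism extending $\sigma$, so that $F$ acts on $G(R)$. Lemma~\ref{lm:degree} and Proposition~\ref{prop:cross} also hold, with the same proofs, for $\hat G(R)$, where $R$ is a $\Lambda$-algebra and $F=\Ad(n)$ with $n\in\hat N_w(R)$. In that case $y$ is chosen for the dual root system.

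For $g\in G(R)$ let $d(g)$ be the least value of $\gamma(y)$, where $\gamma$ runs through the $T$-weights occurring in $\Ad(g)-1\in\End(\Lie G)\otimes R$. We put $d(g)=\infty$ if there are none. The function $d$ takes finitely many values.

\begin{lm}\label{lm:degree}
Let $a,a'\in A(R)$ with $a'\in S(R)F(a)S(R)$. If $a\ne1$, then $d(a')>d(a)$.
\end{lm}

\begin{proof}
The adjoint representation is a closed embedding on $U$ and on ${}^wU$, so $d(a)$ is finite. The weights in $\Ad(a)-1$ are non-empty sums of positive roots. By \eqref{eq:increase}, $m:=d(Fa)$ is larger than $d(a)$, and $m\neq0$ by the choice of $y$. We show that $d(a')\ge m$.

For $s\in S(R)$, all weights in $\Ad(s)$ are non-negative on $y$, by Lemma~\ref{lm:rolle}. This settles the case $m<0$. Let $m>0$. The root coordinates of $u\in{}^wU$ and the matrix entries of $\Ad(u)-1$ are polynomials in each other, which are $T$-homogeneous and have no constant term. So $d(u)\ge m$ if and only if $u$ lies in the group
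\[
U_{\geq m}=\prod_{\alpha\in w\Phi^+,\ \alpha(y)\ge m}U_\alpha(R).
\]
This group is normalized by $S(R)$ and is the product of its intersections with $A(R)$ and $S(R)$. Hence $a'\in A(R)\cap U_{\ge m}S(R)\subseteq U_{\ge m}$.
\end{proof}

\begin{prop}\label{prop:cross}
The map $A(R)\times S(R)\to{}^wU(R)$, $(a,s)\mapsto a^{-1}sF(a)$, is bijective.
\end{prop}

\begin{proof}
Let $A(R)$ act on ${}^wU(R)$ by $u\mapsto a^{-1}uF(a)$. If $u=as$, acting by $a$ gives $sF(a)$, which we write as $a's'$. By Lemma~\ref{lm:degree}, repeating this leads into $S(R)$ after finitely many steps. If $a^{-1}sF(a)\in S(R)$ for some $s\in S(R)$, the lemma with $a'=a$ shows that $a=1$.
\end{proof}

\begin{cor}\label{cor:slice}
The map $g\mapsto gU$ is an equivariant isomorphism from $\{g\in LG:\cL(g)\in LS\}$ onto $\dot X_{\dot w}(b)$.
\end{cor}

\begin{proof}
We argue as in \cite[Proposition~5.12]{Iva23b}. The points of $LG$ with values in a perfect algebra form a group $G(R)$ as above. Torsors under $U$ over $R$ are trivial, so the corresponding points of $\dot X_{\dot w}(b)$ form the set
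\[
\{g:\cL(g)\in U(R)\cdot{}^wU(R)\}/U(R)=\{g:\cL(g)\in{}^wU(R)\}/A(R).
\]
Now apply Proposition~\ref{prop:cross}.
\end{proof}

\subsection{The dual Deligne--Lusztig space}

\begin{prop}\label{prop:Y}
The stack $\cY_w$ is the disjoint union of the $\cY_{w,\theta}$, the map $\pi$ is affine, and $\omega_{\cY_w}\cong\cO_{\cY_w}$. The classical stack underlying $\cY_{w,\theta}$ is $Y_\theta$, with $\pi(s,n)=(\theta,sn)$. The cohomology sheaf of $\cO_{\cY_{w,\theta}}$ in degree $-j$ is $\Omega^j$.
\end{prop}

\begin{proof}
Put $\hat A={}^w\hat U\cap\hat U$. We may normalize $(B',{}^\varphi B')=(\hat B,{}^w\hat B)$. Then $\varphi\in{}^w\hat U\cdot\hat N_w$, and the remaining symmetry group is $\hat T\hat A$. By Proposition~\ref{prop:cross}, dividing by $\hat A$ amounts to requiring $\varphi=sn$ with $s\in\hat S$ and $n\in\hat N_w$.

Write $\tau=\theta a$ with $\theta\in\hat T$ and $a\in\hat A$. The $\hat T$-component of the equation is $w\sigma(\theta)=\theta^q$. It defines the kernel of an isogeny of $\hat T$, which is a finite reduced scheme. Hence $\cY_w=\coprod_\theta\cY_{w,\theta}$, and $\cY_{w,\theta}$ is the quotient by $\hat T$ of the derived fibre over $1$ of
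\[
f\colon\hat S\times\hat N_w\times\hat A\longrightarrow{}^w\hat U,\qquad
f(s,n,a)=(\theta a)^{-q}\cdot s\,\theta^q\,({}^na)\,s^{-1}.
\]
This fibre is affine, and so is $\hat G/\hat T$. Therefore $\pi$ is affine. The tangent complex of $\cY_{w,\theta}$ has the form
\[
\Lie\hat T\longrightarrow\Lie\hat S\oplus\Lie\hat T\oplus\Lie\hat A\longrightarrow\Lie{}^w\hat U=\Lie\hat S\oplus\Lie\hat A .
\]
So the stack is quasi-smooth of virtual dimension $0$, and the determinant of its tangent complex is trivial. This gives $\omega\cong\cO$.

Next let $(s,n,a)$ be a $\Lambda$-point of the fibre. By Lemma~\ref{lm:rolle} and \eqref{eq:increase}, $\Ad(sn)$ strictly raises the lowest $y$-degree of every non-zero vector in $\Lie\hat A$. The logarithm of the unipotent part of $\tau$ lies in $\Lie\hat A$ and is multiplied by $q$ under $\Ad(sn)$, so it vanishes. Thus $\tau$ is semisimple, hence conjugate to $\theta$, and has finite order prime to $p$. Write $\tau^{q^i}=\theta^{q^i}a_i$. The sequence $(a_i)$ is periodic, and the equation gives $a_{i+1}\in\hat S\cdot{}^na_i\cdot\hat S$. If $a\neq1$, then no $a_i$ equals $1$, and $d(a_i)$ increases strictly by Lemma~\ref{lm:degree}. This is impossible, so $a=1$. The equation now says that $s$ commutes with $\theta^q$, or equivalently with $\theta$. So the reduced fibre is $\hat S_\theta\times\hat N_w$.

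At a point $(s,n,1)$ of the fibre, $df$ vanishes along $\hat N_w$. On $(X,X')\in\Lie\hat S\oplus\Lie\hat A$ it takes the value
\[
(\Ad\theta^{-q}-1)X+\Ad(sn)X'-\sum_{i=0}^{q-1}\Ad(\theta^{-i})X' .
\]
The operator $\sum_i\Ad(\theta^{-i})$ is diagonal, and it is invertible because the order of $\theta$ is prime to $q$. As $\Ad(sn)$ raises degrees, $df$ maps $\Lie\hat A$ isomorphically onto a complement of $\Lie\hat S$. It follows that $\ker df$ is the tangent space of $\hat S_\theta\times\hat N_w$, so the classical fibre is smooth. It also follows that the inclusion of $\Lie\hat S_\theta$ identifies the cokernel of $df$ with the tangent bundle along $\hat S_\theta$, equivariantly for $\hat T$. By the excess intersection formula, the cohomology sheaves of the derived structure sheaf are the exterior powers of the dual of this cokernel.
\end{proof}

\section{Approximation by affine Deligne--Lusztig varieties}\label{sec:tower}

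\subsection{Changing the level}
Call a subgroup $H$ of some $I^+_\fc$ \emph{standard} if it is the product, in any order, of $T_{0+}$ and of one group $U_a$ for each gradient $\alpha\in\Phi$. Groups defined by concave functions have such product decompositions \cite[6.4]{BT72}, and this covers all the groups used below. Let $\cS(H)$ be the quotient stack of $H\cdot FH$ by the action $x\mapsto h^{-1}xF(h)$ of $H$. It maps to $\Isoc$ by $x\mapsto x\dot w$, and its fibre over $b$ is
\[
X(H)=\{gH\in LG/H:\cL(g)\in H\cdot FH\}.
\]
The following lemma is a version of the reduction method of Deligne and Lusztig \cite{DL76,GH10} that works at any level.

\begin{lm}\label{lm:level}
Let $H'\subseteq H$ be standard, with $H'$ normal in $H$ and $H/H'=U_a/U_{a+1}$. Let $e\in\{0,1,2\}$ be the number of signs $\pm$ for which $F^{\pm1}U_a\subseteq H$. Then the map $\cS(H')\to\cS(H)$ is
\begin{enumerate}
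\item a $\Ga$-torsor if $e=2$;
\item an isomorphism if $e=1$;
\item a closed immersion if $e=0$, and then $x\in H$ lies over its image if and only if $x\in H'$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $Q=H/H'$ and let $\alpha$ be the gradient of $a$. The group $H\cap FH$ is the product of $T_{0+}$ and its intersections with the root groups, and $F\alpha\ne\alpha$ by ellipticity. So its image in $Q\times FQ$ is a product $Q_1\times Q_2$. Here $Q_1=Q$ if $F^{-1}U_a\subseteq H$, and $Q_1=0$ otherwise. Likewise $Q_2=FQ$ if $FU_a\subseteq H$, and $Q_2=0$ otherwise. Sending $h_1F(h_2)$ to the classes of $h_1$ and $F(h_2)$ therefore defines a map
\[
c=(c_1,c_2)\colon H\cdot FH\longrightarrow Q/Q_1\times FQ/Q_2 .
\]
It satisfies $c^{-1}(0)=H'\cdot FH'$ and $c(h^{-1}xF(h))=c(x)+(-\bar h,F\bar h)$.

The fibre of $\cS(H')\to\cS(H)$ over $x$ is thus the scheme of $\bar h\in Q$ with $c(x)=(\bar h,-F\bar h)$. For $e=2$ there is no condition. For $e=1$ there is one equation, and it has a unique solution since $F\colon Q\to FQ$ is an isomorphism of perfect schemes. For $e=0$ there is at most one solution, which exists if and only if $Fc_1(x)+c_2(x)=0$. For $x\in H$ we have $c_2(x)=0$, and the condition becomes $x\in H'$.
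\end{proof}

\subsection{The tower}
Let $\mathbf x$ be the fixed point of $F$ in the apartment, and put $\mathbf x_t=\mathbf x+ty$ for $t>0$. Affine roots take rational values at $\mathbf x$. By the choice of $y$, no $\mathbf x_t$ lies on two walls. So the ray passes through a gallery $\fc_0,\fc_1,\dots$. Let $\alpha_n$ be the root of the step from $\fc_n$ to $\fc_{n+1}$. Then $\alpha_n(y)>0$, and Lemma~\ref{lm:rolle} gives:
\begin{equation}\label{eq:gallery}
\text{no $\alpha_n$ lies in $-\Phi_w$, and each root in $\Phi_w$ equals $\alpha_n$ for infinitely many $n$.}
\end{equation}
For an affine root $a$ with gradient $\alpha$ we have
\begin{equation}\label{eq:signs}
(Fa)(\mathbf x_t)-a(\mathbf x_t)=t\,\alpha(\lambda),\qquad
(F^{-1}a)(\mathbf x_t)-a(\mathbf x_t)=-t\,\alpha(F\lambda).
\end{equation}
These two numbers are non-zero. Both are negative exactly when $\alpha\in\Phi_w$, and both are positive exactly when $\alpha\in-\Phi_w$.

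Put $I_n=I^+_{\fc_n}$, $I_n'=I_n\cap I_{n+1}$ and $S_n=LS\cap I_n$. Let $\ell_n$ be the number of walls between $\fc_n$ and $F\fc_n$. By \eqref{eq:gallery} the groups $S_n$ increase and exhaust $LS$. By Corollary~\ref{cor:slice}, $\bar X(b)$ is the increasing union of the closed subspaces
\[
\bar X_n=\{g\in LG:\cL(g)\in S_n\}/T_{0+}^F .
\]
The map $g\mapsto gI_n$ sends $\bar X_n$ to $X(I_n)$, and it factors through $X(I_n')$.

\begin{thm}\label{thm:tower}
The following hold for all $n\ge0$ and all $b$.
\begin{enumerate}
\item Consider the maps $\cS(I_n)\leftarrow\cS(I_n')\to\cS(I_{n+1})$. If $\alpha_n\notin\Phi_w$, both are isomorphisms and $\ell_{n+1}=\ell_n$. If $\alpha_n\in\Phi_w$, the first is a $\Ga$-torsor, the second is a closed immersion, and $\ell_{n+1}=\ell_n+2$.
\item The preimage of $X(I_n')$ under $\bar X_{n+1}\to X(I_{n+1})$ is $\bar X_n$.
\item The map $\bar X_n\to X(I_n)$ is the limit of a tower of $\Ga$-torsors.
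\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $a$ be the affine root that becomes positive at this step, and let $a(\mathbf x_t)=0$. The group $I_n'$ is normal in $I_{n+1}$ and in $I_n$, and the quotients are represented by $U_a$ and $U_{-a}$. Let $e$ be the number of signs with $(F^{\pm1}a)(\mathbf x_t)>0$. Then the invariant of Lemma~\ref{lm:level} is $e$ for $I_n'\subseteq I_{n+1}$ and $2-e$ for $I_n'\subseteq I_n$. By \eqref{eq:gallery} and \eqref{eq:signs}, $e=0$ if $\alpha_n\in\Phi_w$, and $e=1$ otherwise. This gives the claims about the maps.

Only the walls of $a$ and $Fa$ can contribute to $\ell_{n+1}-\ell_n$. The first contributes $-1$ or $1$ according as $(F^{-1}a)(\mathbf x_t)$ is positive or negative. The second does so according to the sign of $(Fa)(\mathbf x_t)$. Hence $\ell_{n+1}-\ell_n=2-2e$.

(ii) If $\alpha_n\notin\Phi_w$, then $S_n=S_{n+1}$. Otherwise use Lemma~\ref{lm:level}(iii) and $S_{n+1}\cap I_n'=S_n$.

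(iii) Choose $t$ such that $\mathbf x_t\in\fc_n$ and distinct affine roots take distinct values at $\mathbf x_t$. Let $a_1,a_2,\dots$ be the affine roots that are positive at $\mathbf x_t$ and have gradient outside $\Phi_w$, ordered so that the values $r_i=a_i(\mathbf x_t)$ increase. Put $r_0=0$. Let $K_i$ be the Moy--Prasad subgroup of depth $r_i+$ at $\mathbf x_t$, which is normal in $I_n$. Put $H_i=T_{0+}S_nK_i$. These groups are standard, $H_0=I_n$, and their intersection is $H_\infty=T_{0+}S_n$.

Since $[U_{a_i},I_n]\subseteq K_i$, the group $H_i$ is normal in $H_{i-1}$, with quotient $U_{a_i}/U_{a_i+1}$. By \eqref{eq:signs}, at least one of $F^{\pm1}a_i$ exceeds $r_i$ at $\mathbf x_t$. So $X(H_i)\to X(H_{i-1})$ is a $\Ga$-torsor or an isomorphism, by Lemma~\ref{lm:level}.

It remains to identify the limit. We have $S\subseteq{}^wU$ and $FS\subseteq{}^wU^-$. So the big cell ${}^wU\cdot T\cdot{}^wU^-$ shows that
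\[
H_\infty\cdot FH_\infty\cong S_n\times T_{0+}\times FS_n
\]
is a closed subscheme of $LG$, and that its points over an algebraically closed field form a $\varpi$-adically closed set. As $H_i\cdot FH_i=K_iH_\infty\cdot FH_\infty\cdot FK_i$ and perfect schemes are reduced, we get $\bigcap_iH_i\cdot FH_i=H_\infty\cdot FH_\infty$. The limit of the $X(H_i)$ is therefore
\[
\{g:\cL(g)\in S_nT_{0+}FS_n\}/H_\infty=\{g:\cL(g)\in S_nT_{0+}\}/T_{0+}=\bar X_n .
\]
For the first equality, use the action of $S_n$ to remove the factor $FS_n$. The second is Lang's theorem for the connected pro-unipotent group $T_{0+}$.
\end{proof}

\subsection{Homology}
Let $\cR_n$ be the $*$-pushforward of $\omega[-\ell_n]$ along $\cS(I_n)\to\Isoc$. Pushforward along a $\Ga$-torsor sends $\omega$ to $\omega[2]$, and for a closed immersion $i$ there is a natural map $i_*\omega\to\omega$. So Theorem~\ref{thm:tower}(i) yields transition maps $t_n\colon\cR_n\to\cR_{n+1}$. They commute with the action of $\mathbb T^F=T_w(k)_0/T_w(k)_{0+}$ by right multiplication.

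\begin{Def}\label{def:R}
We put $\cR_{\dot w}=\colim_n\cR_n$. Thus
\[
H_j(b)=H^{-j}(i_b^!\cR_{\dot w})=\colim_n H^{\rm BM}_{j+\ell_n}(X(I_n),\Lambda).
\]
\end{Def}

This is the usual way to renormalize Borel--Moore homology in infinite dimensions; compare \cite{Lus79,Boy12,BKV22}. By Theorem~\ref{thm:tower}(iii), the $n$-th term is the homology of $\bar X_n$, with the shifts coming from the affine lines removed. By part (ii), $t_n$ is the pushforward along $\bar X_n\subseteq\bar X_{n+1}$. Theorem~\ref{thm:main} shows that the result does not depend on $\lambda$.

\begin{rem}
Take $b=\dot w$. The point $\mathbf x$ lies in the closure of $\fc_0$. By Lang's theorem, $X(I_0)$ is a disjoint union of classical Deligne--Lusztig varieties for the reductive quotient at $\mathbf x$, and $\bar X_0$ is the image of the translates of the integral piece. If $w$ is Coxeter, then $\bar X_0=\bar X(b)$ by \cite{Iva23b,Nie23}. In that case all $i_b^!t_n$ are isomorphisms, and Definition~\ref{def:R} gives back the compact induction of the homology of a classical Deligne--Lusztig variety.
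\end{rem}

\section{Intertwining operators and Bruhat strata}\label{sec:intertwiners}

\subsection{Wakimoto objects}
For $z\in\widetilde W$ put $J_z=\nabla_{\varpi^\xi}^{-1}\star\nabla_{\varpi^\xi z}$, with $\xi$ sufficiently dominant. These are Mirkovi\'c's Wakimoto objects; see \cite{AB09}. Up to isomorphism $J_z$ does not depend on $\xi$, and
\[
J_{\varpi^\mu z}\cong J_{\varpi^\mu}\star J_z,\qquad \sigma J_z\cong J_{\sigma(z)},\qquad J_{zv}\cong J_z\star\nabla_v\ \text{ if }\ell(v)=0 .
\]
By Theorem~\ref{thm:zhu}(ii), $\bB$ turns left or right convolution with $J_{\varpi^\mu}$ into the twist by the line bundle of $\mu$ on the first or second factor of $\cZ$.

Let $r$ be a simple affine reflection, and let $\alpha$ be the root of the step from $z\fa$ to $zr\fa$. We have $\ell(\varpi^\xi zr)>\ell(\varpi^\xi z)$ if and only if the step leads away from the alcove $\fa+\xi$, that is, if and only if $\alpha$ is negative. This gives the alcove walk rule (compare \cite{Gor07})
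\begin{equation}\label{eq:walk}
J_{zr}\cong J_z\star\nabla_r^{\epsilon(\alpha)},\qquad
\epsilon(\alpha)=\begin{cases}1&\text{if }\alpha\in\Phi^-,\\-1&\text{if }\alpha\in\Phi^+.\end{cases}
\end{equation}

For $u\in W$ and $z\in\widetilde W$ put
\[
M(u,z)=J_z\star J_{u^{-1}z}^{-1}.
\]
Up to isomorphism it depends only on $u$ and the alcove $z\fa$. Clearly $M(uu',z)\cong M(u,z)\star M(u',u^{-1}z)$. By \eqref{eq:walk},
\begin{equation}\label{eq:Mstep}
M(u,zr)\cong\begin{cases}M(u,z)&\text{if }\pm\alpha\notin\Phi_u,\\ J_z\star\nabla_r\star\nabla_r\star J^{-1}_{u^{-1}z}&\text{if }\alpha\in\Phi_u.\end{cases}
\end{equation}
In both cases there is a generator $M(u,z)\to M(u,zr)$. In the second case it is induced by $\eta_r$.

\subsection{Simple reflections}
Let $s\in W$ be the reflection in a simple root $\beta$, so that $\Phi_s=\{-\beta\}$. Any two alcoves in the strip $n<-\beta<n+1$ are joined by a gallery inside the strip. By \eqref{eq:Mstep}, the objects $M(s,z)$ with $z\fa$ in this strip are all isomorphic. Choose one and call it $K_s(n)$. Choose generators $f_n\colon K_s(n)\to K_s(n+1)$.

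\begin{prop}\label{prop:rankone}
We have $\bB(\colim_nK_s(n))\cong\iota_{s*}\omega$.
\end{prop}

\begin{proof}
We suppress $\bB$ from the notation. Each strip contains an alcove $\varpi^\mu\fa$ or $\varpi^\mu s\fa$. Hence $K_s(n)\cong J_{\varpi^\mu}\star\nabla_s^{\pm1}\star J_{\varpi^{s\mu}}^{-1}$ for some $\mu$. Consider the smooth variety of pairs of Borel subgroups of $\hat G$ in position $1$ or $s$. The equivariant line bundle of weight $(\mu,-s\mu)$ on it is trivial on the open orbit, so it is the bundle of a multiple of the diagonal. By Theorem~\ref{thm:zhu}(iii) we conclude that
\[
K_s(n)\cong\omega_{\cZ_s}(m_nD_s)\qquad\text{for some }m_n\in\bZ .
\]

Next we compute the cone of $f_n$. Take a step from $z\fa$ to $zr\fa$ that leads from the $n$-th strip to the next one. Then $zr=\varpi^\mu sz$ for some $\mu\in\bZ\beta^\vee$. By Lemma~\ref{lm:eta} and \eqref{eq:walk}, the cone is
\[
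J_z\star\nabla_r\star C\star J_{sz}^{-1}\cong J_{\varpi^\mu}\star\bigl(J_{sz}\star C\star J_{sz}^{-1}\bigr)
\]
with $0\ne C\in\cH_1$. The bracket lies in $\cH_1$. By Theorem~\ref{thm:zhu}(i), $f_n$ is an isomorphism away from the diagonal. It is not an isomorphism on all of $\cZ$, since $C\ne0$.

An element of $E=\End(K_s(n))$ that acts invertibly away from the diagonal is a unit, because $\cZ_s^\circ$ has points over every point of $\hat T$ of finite order prime to $p$. Suppose that $m_{n+1}\le m_n$. Then the natural inclusion $g\colon K_s(n+1)\to K_s(n)$ is an isomorphism away from the diagonal. So $gf_n$ and $f_ng$ are units and $f_n$ is an isomorphism, which is false. Hence $m_{n+1}>m_n$.

As $f_n$ is a generator, the natural inclusion $K_s(n)\to K_s(n+1)$ equals $cf_n$ for some $c\in E$. Again $c$ is invertible away from the diagonal, hence a unit. So our sequence is isomorphic to the sequence of inclusions of the $\omega_{\cZ_s}(m_nD_s)$, with $m_n\to\infty$. Its colimit is $\iota_{s*}\omega$.
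\end{proof}

\subsection{General case}

\begin{thm}\label{thm:intertwiner}
Let $u\in W$ be arbitrary, and let $z_0\fa,z_1\fa,\dots$ be a gallery. Assume that no step has its root in $-\Phi_u$, and that each root in $\Phi_u$ is the root of infinitely many steps. Then for any choice of generators $M(u,z_n)\to M(u,z_{n+1})$ we have
\[
\bB\bigl(\colim_nM(u,z_n)\bigr)\cong\iota_{u*}\omega .
\]
\end{thm}

\begin{proof}
Let $u=s_1\cdots s_l$ be a reduced expression, with simple roots $\beta_1,\dots,\beta_l$. The elements of $\Phi_u$ are the roots $\gamma_i=-s_1\cdots s_{i-1}\beta_i$. The object $M(u,z_n)$ is the convolution of the $M(s_i,s_{i-1}\cdots s_1z_n)$. Thus
\[
M(u,z_n)\cong K_{s_1}(k_{1,n})\star\dots\star K_{s_l}(k_{l,n}),
\]
where the integer $k_{i,n}$ grows by $1$ at the steps with root $\gamma_i$ and is unchanged at all other steps. The generators in rank one induce generators between these products. They agree with the chosen ones up to units of $E$, so the two sequences are isomorphic. The sequence $(k_{1,n},\dots,k_{l,n})$ is cofinal in $\bZ^l$, and convolution preserves colimits in each variable. By Proposition~\ref{prop:rankone}, $\bB$ sends the colimit to $\iota_{s_1*}\omega\star\dots\star\iota_{s_l*}\omega$. This is $\iota_{u*}\omega$ by \eqref{eq:strata}.
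\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Lifting the transition maps}
We return to the gallery $(\fc_n)$ of Section~\ref{sec:tower}. Choose $z_n\in N(\breve k)$ with $z_n\fa=\fc_n$ and $z_{n+1}=z_n\dot s_n$, where $\dot s_n$ lifts a simple affine reflection $s_n$. Put $v_n=z_n^{-1}\dot w\sigma(z_n)$, so that $\ell(v_n)=\ell_n$. The map $gI_n\mapsto gz_nI^+$ identifies $X(I_n)$ with $\{x:x\xrightarrow{v_n}x^\sharp\}$. Hence
\[
\cR_n=\Ch(\nabla^+_{v_n})=\Ch(\nabla_{v_n}).
\]

\begin{lm}\label{lm:lift}
Put $Q_n=\nabla_{s_n}^{\epsilon(\alpha_n)}$. There are a generator $\phi_n\colon\nabla_{v_n}\to Q_n\star\nabla_{v_{n+1}}\star\sigma Q_n^{-1}$ and an isomorphism of functors $c_n\colon\Ch(Q_n\star(-)\star\sigma Q_n^{-1})\to\Ch$ on $\cH$ such that $t_n=c_n\circ\Ch(\phi_n)$.
\end{lm}

\begin{proof}
Write $\dot s=\dot s_n$, $v=v_n$ and $v'=v_{n+1}=\dot s^{-1}v\sigma(\dot s)$. The map $g\mapsto(gz_nI^+,gz_{n+1}I^+)$ identifies $LG/I_n'$ with the space of pairs $x\xrightarrow{\dot s}x'$. The maps from $X(I_n')$ to $X(I_n)$ and to $X(I_{n+1})$ send such a pair to $x$ and to $x'$. The statements about lengths below follow from the count of walls in the proof of Theorem~\ref{thm:tower}(i).

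\emph{Case $\alpha_n\in\Phi^-\smallsetminus\Phi_w$.} Here $v=\dot su$ and $v'=u\sigma(\dot s)$, and in both products the lengths add. Since $I_n'\cdot FI_n'\subseteq I_{n+1}\cdot FI_n$, a point of $X(I_n')$ gives a chain $x\xrightarrow{\dot s}x'\xrightarrow{u}x^\sharp$. Such a chain is determined by $x$. So the isomorphism $X(I_n)\cong X(I_{n+1})$ is the rotation, and $t_n$ is \eqref{eq:rotation} with $P=\nabla^+_{\dot s}$ and $A=\nabla^+_u$. Let $c_n$ be given by \eqref{eq:rotation} for this $P$. Let $\phi_n$ be the isomorphism $\nabla_v\cong\nabla_{\dot s}\star\nabla_u\cong\nabla_{\dot s}\star\nabla_{v'}\star\sigma\nabla_{\dot s}^{-1}$.

\emph{Case $\alpha_n\in\Phi^+$.} Here $v'=\dot s^{-1}u$ and $v=u\sigma(\dot s^{-1})$, and the lengths add. This is the previous case with $v$ and $v'$ exchanged. So $t_n$ is the inverse of \eqref{eq:rotation} for $P=\nabla^+_{\dot s^{-1}}$. We use this inverse to define $c_n$, and $\phi_n$ is again an isomorphism.

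\emph{Case $\alpha_n\in\Phi_w$.} Here $\ell(v')=\ell(v)+2$. Rotation identifies the space of chains
\[
x\xrightarrow{\dot s}x'\xrightarrow{\dot s^{-1}}x''\xrightarrow{v}x^\sharp
\]
with $X(I_{n+1})$, by sending a chain to $x'$. The space $X(I_n')$ consists of all pairs $x\xrightarrow{\dot s}x'$ with $x\in X(I_n)$, so it corresponds to the closed subspace $x''=x$. By the definitions of $t_n$ and $\eta^+_{s_n}$ and by base change, $t_n$ is $\Ch(\eta_{s_n}^+\star\nabla_v^+)$ followed by \eqref{eq:rotation} for $P=\nabla^+_{\dot s}$. Take $c_n$ as in the first case, and
\[
\phi_n=\eta_{s_n}\star\nabla_v\colon\ \nabla_v\longrightarrow\nabla_{\dot s}\star\nabla_{\dot s^{-1}}\star\nabla_v\cong\nabla_{\dot s}\star\nabla_{v'}\star\sigma\nabla_{\dot s}^{-1}.
\]
This is a generator by Lemma~\ref{lm:eta}.
\end{proof}

The signs in Lemma~\ref{lm:lift} are the same as those in \eqref{eq:walk}. This is why Wakimoto objects appear.

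\begin{prop}\label{prop:trace}
For suitable generators as transition maps, we have
\[
\cR_{\dot w}\cong\Ch\bigl(J_{\varpi^\nu}\star\colim_nM(w,\varpi^{-\nu}z_n)\bigr).
\]
The summand $\cR_{\dot w,\theta}$ is cut out by the idempotent of $E$ at $\theta$.
\end{prop}

\begin{proof}
Put $P_0=J_{z_0}$ and $P_{n+1}=P_n\star Q_n$. By \eqref{eq:walk}, $P_n\cong J_{z_n}$. Put $M_n=P_n\star\nabla_{v_n}\star\sigma P_n^{-1}$. Then $\phi_n$ induces a generator $M_n\to M_{n+1}$.

We define isomorphisms of functors $\kappa_n\colon\Ch(P_n\star(-)\star\sigma P_n^{-1})\to\Ch$ inductively. For $\kappa_0$ we use \eqref{eq:rotation}. On an object $A$, we let $\kappa_{n+1}$ be $\kappa_n$ for the object $Q_n\star A\star\sigma Q_n^{-1}$, followed by $c_n$. By Lemma~\ref{lm:lift} and the naturality of $\kappa_n$, these isomorphisms identify the sequence $\Ch(M_n)$ with the sequence $(\cR_n,t_n)$. So $\cR_{\dot w}\cong\Ch(\colim_nM_n)$.

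It remains to compute $M_n$. Let $\mathbf x_t\in\fc_n$. The alcoves $\tilde w^{-1}z_n\fa$ and $\sigma(z_n)\fa$ have relative position $v_n$. They contain the points $\tilde w^{-1}\mathbf x_t$ and $\sigma\mathbf x_t$, and
\[
\sigma\mathbf x_t-\tilde w^{-1}\mathbf x_t=\sigma(\mathbf x_t-F^{-1}\mathbf x_t)=-t\,\sigma(\lambda)
\]
is antidominant. So all steps of a minimal gallery from the first alcove to the second have negative roots. By \eqref{eq:walk}, $J_{\sigma(z_n)}\cong J_{\tilde w^{-1}z_n}\star\nabla_{v_n}$. Therefore
\[
M_n\cong J_{z_n}\star J^{-1}_{\tilde w^{-1}z_n}\cong J_{\varpi^\nu}\star M(w,\varpi^{-\nu}z_n).
\]

Finally, conjugation by $z_n^{-1}$ identifies $\mathbb T^F$ with $\mathbb T^{v_n\sigma}$. So the $\theta$-part of $\cR_n$ is cut out by the idempotent at $z_n^{-1}(\theta)$ acting on $\nabla_{v_n}$. On $M_n$ this becomes the idempotent at $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
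By \eqref{eq:gallery}, the gallery $(\varpi^{-\nu}z_n\fa)$ satisfies the hypotheses of Theorem~\ref{thm:intertwiner} for $u=w$. Combining that theorem with Proposition~\ref{prop:trace} and Theorem~\ref{thm:zhu}(iv), we obtain
\[
\bL(\cR_{\dot w})\cong\widehat\Ch\bigl(\iota_{w*}\omega\otimes\cO(\nu)\bigr)\cong\pi_*\bigl(\omega_{\cY_w}\otimes\cO(\nu)\bigr).
\]
The second isomorphism is base change for the square defining $\cY_w$. By Proposition~\ref{prop:Y}, $\omega_{\cY_w}\cong\cO_{\cY_w}$. By Theorem~\ref{thm:zhu}(i), the idempotent at $\theta$ cuts out $\cY_{w,\theta}$. This proves (i). Part (ii) follows from Proposition~\ref{prop:Y}, because pushforward along an affine map is $t$-exact. \qed

\subsection{Proof of Corollary~\ref{cor:functorial}}
(i) The roots of $\hat G$ that take the value $1$ on $\theta$ form a $w\sigma$-stable set. Every $w\sigma$-orbit of roots contains a root of $\hat S$, as we saw in the proof of Lemma~\ref{lm:rolle}. So $\hat S_\theta=1$ if and only if $\theta$ is non-singular, and the first claim follows from Theorem~\ref{thm:main}(ii). In that case $\cY_{w,\theta}=\hat N_w/\hat T$. The choice of a point of $\hat N_w$ gives an unramified $L$-embedding, and it identifies this stack with the stack of parameters of $T_w$ with inertial part $\theta$.

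(ii) By the proof of Proposition~\ref{prop:Y}, the tautological $\hat B$-torsor on $\cY_w$ reduces to $\hat T$. Hence $\pi^*V\cong\bigoplus_i\cO(\mu_i)$. Now use the projection formula, and apply Theorem~\ref{thm:main} to the lifts $\dot w$ and $\varpi^{\mu_i}\dot w$. \qed

\subsection{Quasi-split case}
We prove Corollary~\ref{cor:whittaker}.

(i) The representation $\cind_{I^+(k)}^{G(k)}\psi$ is projective, and $i_1$ is a closed immersion. So Theorem~\ref{thm:zhu}(v) and Theorem~\ref{thm:main} give
\[
H_j(1)_\theta^\psi\cong\Ext^{-j}\bigl(\cO_{\Loc},\pi_*\cO_{\cY_{w,\theta}}(\nu)\bigr)=H^{-j}(\cY_{w,\theta},\cO(\nu)).
\]
The stack $\cY_{w,\theta}$ is the quotient of an affine derived scheme by a torus, so taking global sections is exact. The right side is therefore $\Gamma(Y_\theta,\Omega^j(\nu))$. If $G$ is semisimple, $\hat T$ acts transitively on $\hat N_w$ with stabilizer $\hat T^{w\sigma}$, so that $Y_\theta=\hat S_\theta/\hat T^{w\sigma}$.

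(ii) Let $x_1,\dots,x_d$ be root coordinates on $\hat S_\theta$. By ellipticity there is an $m\geq1$ such that $m$ times any root lies in $(1-w\sigma)X^*(\hat T)$. So there is an invertible function $h$ on $\hat N_w$ such that $h\cdot(x_1\cdots x_j)^m$ is $\hat T$-invariant. Its product with $d\log x_1\wedge\dots\wedge d\log x_j$ is a non-zero invariant regular $j$-form.

(iii) Let $\mathfrak Z$ be the depth zero part of the Bernstein centre of $G(k)$. It is a finitely generated $\Lambda$-algebra of dimension $\rk_kG$. If $H_j(1)_\theta$ is finitely generated, then $H_j(1)_\theta^\psi$ is a finite $\mathfrak Z$-module \cite{Ber84}. The action of $\mathfrak Z$ factors through the endomorphism ring of $\cind_{I^+(k)}^{G(k)}\psi$, which $\bL$ identifies with $H^0(\Loc,\cO)$. Hence it factors through a homomorphism from $\mathfrak Z$ to the domain $\Gamma(Y_\theta,\cO)$.

By (ii), $\Gamma(Y_\theta,\Omega^j)$ is a non-zero torsion-free module over this domain, so the domain is itself finite over $\mathfrak Z$. Let $Z$ be the centre of $G$. For $\theta=1$, all stabilizers of $\hat T$ on $\hat S\times\hat N_w$ have dimension $\rk_kZ$, so the domain has dimension $\ell(w)+\rk_kZ$. It follows that $\ell(w)\le\rk_kG-\rk_kZ$, which is the number of $\sigma$-orbits of simple reflections. A reduced expression of an elliptic element meets each of these orbits. Hence $w$ is Coxeter. \qed

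\begin{thebibliography}{BKV22}

\bibitem[AB09]{AB09} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. \textbf{170} (2009).

\bibitem[Ber84]{Ber84} J.~Bernstein, \emph{Le ``centre'' de Bernstein}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Bez16]{Bez16} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[BR12]{BR12} R.~Bezrukavnikov and S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[BKV22]{BKV22} A.~Bouthier, D.~Kazhdan and Y.~Varshavsky, \emph{Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. \textbf{408} (2022).

\bibitem[Boy12]{Boy12} M.~Boyarchenko, \emph{Deligne--Lusztig constructions for unipotent and $p$-adic groups}, arXiv:1207.5876.

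\bibitem[BT72]{BT72} F.~Bruhat and J.~Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES \textbf{41} (1972).

\bibitem[Cha24]{Cha24} C.~Chan, \emph{The scalar product formula for parahoric Deligne--Lusztig induction}, arXiv:2405.00671.

\bibitem[CI21]{CI21} C.~Chan and A.\,B.~Ivanov, \emph{Affine Deligne--Lusztig varieties at infinite level}, Math. Ann. \textbf{380} (2021).

\bibitem[CI23]{CI23} C.~Chan and A.\,B.~Ivanov, \emph{On loop Deligne--Lusztig varieties of Coxeter-type for inner forms of $\mathrm{GL}_n$}, Camb. J. Math. \textbf{11} (2023).

\bibitem[DL76]{DL76} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

\bibitem[DT25]{DT25} G.~Dhillon and J.~Taylor, \emph{Tame local Betti geometric Langlands}, arXiv:2501.14157.

\bibitem[Fen24]{Fen24} T.~Feng, \emph{Modular functoriality in the local Langlands correspondence}, preprint.

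\bibitem[G\"or07]{Gor07} U.~G\"ortz, \emph{Alcove walks and nearby cycles on affine flag manifolds}, J. Algebraic Combin. \textbf{26} (2007).

\bibitem[GH10]{GH10} U.~G\"ortz and X.~He, \emph{Dimensions of affine Deligne--Lusztig varieties in affine flag varieties}, Doc. Math. \textbf{15} (2010).

\bibitem[HL12]{HL12} X.~He and G.~Lusztig, \emph{A generalization of Steinberg's cross section}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem[HN12]{HN12} X.~He and S.~Nie, \emph{Minimal length elements of finite Coxeter groups}, Duke Math. J. \textbf{161} (2012).

\bibitem[Iva23a]{Iva23a} A.\,B.~Ivanov, \emph{Arc-descent for the perfect loop functor and $p$-adic Deligne--Lusztig spaces}, J. reine angew. Math. \textbf{794} (2023).

\bibitem[Iva23b]{Iva23b} A.\,B.~Ivanov, \emph{On a decomposition of $p$-adic Coxeter orbits}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023), Art.~19.

\bibitem[IN24]{IN24} A.\,B.~Ivanov and S.~Nie, \emph{The cohomology of $p$-adic Deligne--Lusztig schemes of Coxeter type}, arXiv:2402.09017.

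\bibitem[IN25]{IN25} A.\,B.~Ivanov and S.~Nie, \emph{Convex elements and cohomology of deep level Deligne--Lusztig varieties}, arXiv:2503.13412.

\bibitem[LNY26]{LNY26} B.~Liu, S.~Nie and Z.~Yu, \emph{Deep level Deligne--Lusztig representations of convex type}, arXiv:2611.39676.

\bibitem[Lus76]{Lus76} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. \textbf{38} (1976).

\bibitem[Lus79]{Lus79} G.~Lusztig, \emph{Some remarks on the supercuspidal representations of $p$-adic semisimple groups}, Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979), 171--175.

\bibitem[Mal21]{Mal21} W.~Malten, \emph{From braids to transverse slices in reductive groups}, preprint, 2021.

\bibitem[Nie23]{Nie23} S.~Nie, \emph{Steinberg's cross-section of Newton strata}, preprint, 2023.

\bibitem[Nie24]{Nie24} S.~Nie, \emph{Decomposition of higher Deligne--Lusztig representations}, arXiv:2406.06430.

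\bibitem[NTY24]{NTY24} S.~Nie, P.~Tan and Q.~Yu, \emph{Convex elements and Steinberg's cross-sections}, preprint, 2024.

\bibitem[Ste65]{Ste65} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965).

\bibitem[Zhu25]{Zhu25} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
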